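\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}
\hypersetup{colorlinks=true}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\diag}{\operatorname{diag}}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[The optimal Margulis inequality]{The optimal Margulis inequality for translates of horospherical orbits and applications to escape of mass}
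\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best contraction constant in Margulis' inequality for expanding translates of horospherical orbits. For every diagonalizable flow on a non-compact irreducible arithmetic quotient $G/\Gamma$, and every translation time $\log R>0$, the infimum of the admissible constants over all proper functions equals $R^{-\kappa}$, where $\kappa$ is given explicitly by the root system. On the space of lattices, $\kappa$ is the sum of the positive exponents of the flow. As applications, we prove a recurrence estimate with the best possible exponent, and we compute the entropy in the cusp of all these flows.
\end{abstract}

\maketitle

\section{Introduction}

Let $X=G/\Gamma$ be a non-compact quotient of a semisimple Lie group by a lattice, and let $m$ be its invariant probability measure. Let $a_t=\exp(tY)$ be a non-trivial one-parameter subgroup of $G$ which is diagonalizable over $\R$.

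\begin{defn}
The \emph{horospherical subgroup} expanded by the flow is
\[
H=\{g\in G\mid a_{-t}ga_t\to e\text{ as }t\to+\infty\}.
\]
We fix any compact neighborhood $B$ of the identity in $H$, such as the unit ball, and normalize the Haar measure of $H$ by $\vol(B)=1$. For $R\geq1$ put
\[
A_Rf(x)=\int_Bf(a_{\log R}hx)\,dh .
\]
\end{defn}

\begin{defn}
Call a Borel function $f:X\to[0,\infty)$ \emph{proper} if it is bounded on compact sets and tends to infinity at infinity. A proper function is a \emph{Margulis function for $A_R$ with constant $\alpha\in(0,1)$} if, for some $\beta$, it satisfies \emph{Margulis' inequality}
\begin{equation}\label{eq:margulis}
A_Rf(x)\leq\alpha f(x)+\beta\qquad\text{for all }x\in X.
\end{equation}
We write $\alpha_*(R)$ for the infimum of all $\alpha$ for which such a function exists.
\end{defn}

Inequalities of this kind go back to Eskin--Margulis--Mozes~\cite{EMM} and Eskin--Margulis~\cite{EM}. The main theorem of Katz~\cite{Katz} states that $\alpha_*(R)<1$ for large $R$ on the space of lattices $SL_n(\R)/SL_n(\Z)$. On general homogeneous spaces, contracted height functions were built by Shi~\cite{Shi}, Guan--Shi~\cite{GS} and Rodriguez Hertz--Wang~\cite{RW}. These works do not identify the best rate of contraction, which is what governs the applications to entropy and dimension.

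Sharp rates have been obtained in special cases. Kadyrov, Kleinbock, Lindenstrauss and Margulis~\cite{KKLM} treated the flows on the space of lattices that have two distinct eigenvalues, and their dimension bound was shown to be sharp in~\cite{DFSU}. For groups of real rank one, see Khalil~\cite{Kh}. For unequal weights, Aggarwal--Ghosh~\cite{AG} average over an abelian subgroup of $H$ and obtain an explicit exponent, which is smaller than the one below.

We compute $\alpha_*(R)$ for all flows and all $R>1$. We first state the result in the setting of~\cite{Katz}.

\begin{thm}\label{thm:lattices}
Let $X=SL_n(\R)/SL_n(\Z)$ and $Y=\diag(\lambda_1,\dots,\lambda_n)\neq0$. Then for every $R>1$,
\[
\alpha_*(R)=R^{-\kappa},\qquad\text{where }\kappa=\sum_{\lambda_j>0}\lambda_j .
\]
\end{thm}

From now on, $\mathbf G$ is a connected semisimple $\Q$-group which is almost $\Q$-simple and has $\Q$-rank $r\geq1$. We take $G=\mathbf G(\R)^\circ$ and an arithmetic subgroup $\Gamma\leq G\cap\mathbf G(\Q)$. By Margulis' arithmeticity theorem, this covers all irreducible non-uniform lattices of higher rank, up to isogeny.

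Let $\mathbf P_0$ be a minimal $\Q$-parabolic subgroup, and let $\mathbf P_1,\dots,\mathbf P_r$ be the maximal $\Q$-parabolic subgroups containing it. Choose an Iwasawa decomposition $G=K\exp(\fa)N$ with $\exp(\fa)N\subset\mathbf P_0$. Let $W$ be the Weyl group of $\fa$, let $\rho$ be half the sum of the positive roots, and let $\chi_i\in\fa^*$ be the sum of the roots in the nilradical $\fu_i$ of $\operatorname{Lie}(\mathbf P_i)$. Roots are always counted with multiplicity. After conjugating the flow, we may assume that $Y$ lies in the closed positive chamber of $\fa$. Put $\Pi=\conv(WY)$ and
\begin{equation}\label{eq:kappa}
\kappa_i=\min\{\rho(Y-Z)\mid Z\in\Pi,\ \chi_i(Z)=0\},\qquad\kappa=\min_{1\leq i\leq r}\kappa_i .
\end{equation}

\begin{thm}\label{thm:main}
We have $\kappa>0$, and $\alpha_*(R)=R^{-\kappa}$ for every $R>1$. More precisely, there is a continuous proper function $u:X\to[1,\infty)$, independent of $B$, for which the following hold.
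\begin{enumerate}
\item For every $R>1$ and $\alpha\in(R^{-\kappa},1)$, there is a continuous Margulis function $f$ for $A_R$ with constant $\alpha$ such that $f/u$ and $u/f$ are bounded.
\item For every $\varepsilon>0$ there is $C$ such that $A_Ru\leq CR^{-\kappa+\varepsilon}u+C$ for all $R\geq1$.
\item If $R>1$ and $\alpha<R^{-\kappa}$, then no proper function satisfies~\eqref{eq:margulis}.
\end{enumerate}
\end{thm}

We give two applications. For a compact set $Q\subset X$, let $\ell_T(x,Q)$ be the Lebesgue measure of $\{s\in[0,T]\mid a_sx\notin Q\}$.

\begin{thm}\label{thm:recurrence}
For every $\varepsilon>0$ there are a compact set $Q\subset X$ and a constant $C$ such that
\[
\int_Be^{\kappa\,\ell_T(hx,Q)}\,dh\leq Cu(x)e^{\varepsilon T}\qquad\text{for all }x\in X,\ T\geq0.
\]
This statement is false if $\kappa$ is replaced by any larger number.
\end{thm}

\begin{thm}\label{thm:entropy}
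For every $\varepsilon>0$ there is a compact set $Q\subset X$ such that every $a_1$-invariant probability measure $\mu$ satisfies
\begin{equation}\label{eq:entropy}
h_\mu(a_1)\leq2\rho(Y)-\kappa\,\mu(X\setminus Q)+\varepsilon .
\end{equation}
Moreover, there are $a_1$-invariant probability measures $\mu_n$ which tend to $0$ in the weak-$*$ topology and satisfy $h_{\mu_n}(a_1)\to2\rho(Y)-\kappa$. Thus the entropy in the cusp is exactly $2\rho(Y)-\kappa$.
\end{thm}

The upper bound for the entropy in the cusp was known in real rank one~\cite{EKP}, for Hilbert modular spaces~\cite{Kad}, and for the space of lattices. In the last case it is due to~\cite{KKLM} for two eigenvalues and to Mor~\cite{Mor1,Mor2} for all flows. Mor also announces that his bound is sharp, using the related dimension computation of Solan~\cite{So}. We know of no earlier formula for general $G/\Gamma$.

Our Margulis function is the exponential of a convex function of a vector-valued height. The gradients of this convex function must all give the same decay rate for spherical functions, and they must be compatible with the walls of the Weyl chamber. The main point of the paper is that this can be arranged for every root system with no loss in the exponent. Several ingredients are borrowed. The heights are essentially those of~\cite{EM}. The comparison of $H$-averages with $K$-averages, and the concavity condition on exponents in type $A$, come from~\cite{KKLM}. Auxiliary linear functionals, optimized by convex duality, were used for $SL_n$ in~\cite{Mor1,Mor2}.

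\section{Preliminaries}

Implied constants never depend on the point $x$, the time $T$ or the number of steps $n$, unless indicated. The Killing form and the Cartan involution give an inner product on $\fg=\operatorname{Lie}(G)$. It is $K$-invariant, and $\fa$ acts by symmetric operators. We use the resulting right-invariant Riemannian metrics on $G$ and $H$, and the quotient metric on $X$.

Define $\mathsf k(g)\in K$ and $\sigma(g)\in\fa$ by $g\in\mathsf k(g)e^{\sigma(g)}N$. Then
\begin{equation}\label{eq:cocycle}
\sigma(gg')=\sigma(g\,\mathsf k(g'))+\sigma(g').
\end{equation}
In particular, $\sigma(gg')=\sigma(g')+O(1)$ when $g$ ranges over a compact set.

\subsection{Rational roots}
We use the structure theory of~\cite{BT}. We may assume that $\fa$ contains the Lie algebra $\fs$ of a maximal $\Q$-split torus of $\mathbf P_0$. The roots of $\fs$ form an irreducible root system, possibly non-reduced. Denote its simple roots by $\gamma_1,\dots,\gamma_r$, its fundamental weights by $\omega_1,\dots,\omega_r$, its Weyl group by $W_0$, and the closed positive chamber by $\fs^+$.

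We identify $\fs^*$ with the space of functionals on $\fa$ that vanish on $\fs^\perp$. Differentials of rational characters of $\mathbf P_0$ lie in $\fs^*$. This applies to $\chi_i$, which is a positive multiple of $\omega_i$, and to the half-sum $\rho_0$ of the roots in the nilradical of $\operatorname{Lie}(\mathbf P_0)$. We have $\rho=\rho_0+\rho'$, where $\rho'$ is the half-sum of the positive roots of $\fa$ that vanish on $\fs$.

Every element of $W_0$ is the restriction of an element of $W$ that preserves $\fs$. Composing with reflections in roots that vanish on $\fs$, we can make this element fix $\rho'$. Hence the convex sets
\[
D(c)=\{\nu\in\fs^*\mid(\nu+\rho')(Z)\leq\rho(Y)-c\text{ for all }Z\in\Pi\}
\]
are $W_0$-invariant. Linear programming duality gives
\begin{equation}\label{eq:dual}
\kappa_i=\rho(Y)-\min_{s\in\R}\max_{Z\in\Pi}(\rho-s\omega_i)(Z).
\end{equation}
So $D(c)$ meets the line $\rho_0+\R\omega_i$ if and only if $c\leq\kappa_i$.

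Since $\mathbf G$ is almost $\Q$-simple, $\fu_i$ contains the highest root space of every simple factor of $\fg$. Therefore $\chi_i(Y)>0$. As $\rho$ attains its maximum on $\Pi$ only at $Y$, we get $\kappa>0$. Thus $D(\kappa)$ meets all $r$ lines and does not contain $\rho_0$.

\subsection{Iterating the averaging operator}
Let $t=\log R>0$, and let $h_1,h_2,\dots$ be independent and uniformly distributed in $B$. Given $x_0\in X$, put $x_j=a_th_jx_{j-1}$, so that $A_R^nf(x_0)=\mathbb E f(x_n)$. Put also
\[
\bar h_n=(a_{-(n-1)t}h_na_{(n-1)t})\cdots(a_{-t}h_2a_t)\,h_1 .
\]

\begin{lem}\label{lem:walk}
We have $x_n=a_{nt}\bar h_nx_0$, and the following hold.
\begin{enumerate}
\item There is a compact set $\Omega\subset H$, the same for all $t\geq1$, which contains every $\bar h_n$ and satisfies
\[
a_{jt-s}\bar h_nx_0\in\Omega\,a_{-s}x_j\qquad(0\leq j\leq n,\ s\geq0).
\]
\item The law of $\bar h_n$ has density at most $1$. If $B_0$ is a compact subset of the interior of $B$ and $t$ is large enough, then the density equals $1$ on $B_0$ for all $n\geq1$.
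\end{enumerate}
\end{lem}

\begin{proof}
For $s\geq0$, conjugation by $a_{-s}$ contracts distances in $H$ by a factor $e^{-cs}$, with $c>0$. Summing a geometric series, we find a closed ball $\Omega$ about $e$ that contains all $\bar h_n$. We have $a_{jt}\bar h_nx_0=\bar h'x_j$, where $\bar h'\in\Omega$ is the analogous product formed from $h_{j+1},\dots,h_n$. This gives the first identity and, since $a_{-s}\Omega a_s\subset\Omega$, also (1).

For (2), write $\bar h_n=h'h_1$, where $h'\in a_{-t}\Omega a_t$ is independent of $h_1$. The density at $h$ is the probability that $h'^{-1}h\in B$. Finally, $a_{-t}\Omega a_t$ shrinks to $e$ as $t\to\infty$.
\end{proof}

\subsection{A vector-valued height}
Let $v_i$ be a rational vector spanning the line $\bigwedge^{\dim\fu_i}\fu_i$, and let $V_i\subset\bigwedge^{\dim\fu_i}\fg$ be the subrepresentation it generates. Then
\[
\|gv_i\|=e^{\chi_i(\sigma(g))}\|v_i\|\qquad(g\in G).
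\]
Fix a $\Gamma$-invariant lattice $\Lambda_i\subset V_i(\Q)$ containing $v_i$, and put
\[
d_i(g\Gamma)=\min\{\|gv\|\mid0\neq v\in\Lambda_i\}.
\]
We define a continuous map $\eta:X\to\fs$ by $\chi_i(\eta(x))=-\log d_i(x)$ for $1\leq i\leq r$.

\begin{lem}\label{lem:height}
The map $\eta$ is proper, and its image lies within bounded distance of $\fs^+$. There are elements $k_x\in K$, for $x\in X$, with the following property. For every compact set $\Theta\subset G$ there is $M\geq1$ such that, for all $x\in X$ and $g\in\Theta$, we have $|\eta(gx)-\eta(x)|\leq M$ and
\begin{equation}\label{eq:height}
\chi_i(\eta(gx)-\eta(x))=-\chi_i(\sigma(gk_x))\qquad\text{whenever }\gamma_i(\eta(x))\geq M.
\end{equation}
\end{lem}

\begin{proof}
The bound on $|\eta(gx)-\eta(x)|$ is clear. By reduction theory~\cite[12.2, 13.1]{Bo}, we can write $x=g_0e^{-Z}q\Gamma$. Here $Z\in\fs^+$, the element $g_0$ lies in a fixed compact subset of $\mathbf G(\R)$, and $q$ lies in a fixed finite subset of $\mathbf G(\Q)$. Since $\mathbf G(\R)=K\mathbf P_0(\R)$, we can choose $k_x\in K$ with $g_0\in k_x\mathbf P_0(\R)$.

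Let $v$ generate $q\Lambda_i\cap\R v_i$. Then $\|g_0e^{-Z}v\|\asymp e^{-\chi_i(Z)}$. The space $V_i$ is generated from $v_i$ by the nilradical opposite to $\fu_i$. So it is the sum of $\R v_i$ and of weight spaces of $\fs$ whose weights have the form $\chi_i-\gamma_i-\sum_jn_j\gamma_j$, with $n_j\geq0$. These weight spaces are rational, so the non-zero weight components of vectors in $q\Lambda_i$ are bounded below. Consequently
\[
\|g_0e^{-Z}v'\|\gg e^{\gamma_i(Z)-\chi_i(Z)}\qquad\text{for all }v'\in q\Lambda_i\setminus\R v_i .
\]
It follows that $\eta(x)=Z+O(1)$, which proves the first sentence of the lemma. It also follows that if $\gamma_i(Z)$ is large in terms of $\Theta$, then $d_i(gx)=\|gg_0e^{-Z}v\|$ for all $g\in\Theta\cup\{e\}$. As $g_0e^{-Z}v$ is proportional to $k_xv_i$, this gives~\eqref{eq:height}.
\end{proof}

\subsection{The main lemma}
Write $E=\fs^*$, and let $E^+$ be the cone spanned by the $\omega_i$. The construction of the Margulis function rests on the following statement about root systems.

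\begin{lem}[Main Lemma]\label{lem:main}
Let $D\subset E$ be a $W_0$-invariant convex set which meets each of the lines $\rho_0+\R\omega_i$ and does not contain $\rho_0$. Then there is a $W_0$-invariant convex polytope $\Delta\subset E$, containing $0$ in its interior, such that
\[
\rho_0-\phi\in D\qquad\text{for all }\phi\in\partial\Delta\cap E^+.
\]
\end{lem}

\section{Proof of Lemma~\ref{lem:main}}\label{sec:roots}

We number the simple roots as in~\cite{Bou}. Write $\xi\preceq\nu$ if $\langle\nu-\xi,\omega_i\rangle\geq0$ for all $i$. Recall that if $\nu\in E^+$, then $w\nu\preceq\nu$ for all $w\in W_0$, and
\[
\conv(W_0\nu)=\{\xi\mid w\xi\preceq\nu\text{ for all }w\in W_0\}.
\]
In particular,
\begin{equation}\label{eq:dominance}
\nu\in D\cap E^+,\quad\xi\in E^+,\quad\xi\preceq\nu\quad\Longrightarrow\quad\xi\in D.
\end{equation}

For $J\subset\{1,\dots,r\}$, let $\rho_J$ be the orthogonal projection of $\rho_0$ to the span of $\{\gamma_j\}_{j\in J}$. It is the half-sum of the positive roots in that span. So $w_J\rho_J=-\rho_J$, where $w_J$ is the longest element of the corresponding Weyl group. When $J$ is the complement of $\{i\}$ we write $\rho^{(i)}$ for $\rho_J$. Thus
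\[
\rho_0=\rho^{(i)}+c_i\omega_i,\qquad c_i=\langle\rho_0,\omega_i\rangle/|\omega_i|^2 .
\]

Let $w_0$ be the longest element of $W_0$, and define $i^*$ by $-w_0\omega_i=\omega_{i^*}$. If $J$ is the complement of $\{i\}$, then $w_0w_J$ maps $\rho^{(i)}+\tau\omega_i$ to $\rho^{(i^*)}-\tau\omega_{i^*}$. Hence
\begin{equation}\label{eq:flip}
\rho_0-s\omega_i\in D\quad\Longleftrightarrow\quad\rho_0-(2c_i-s)\omega_{i^*}\in D.
\end{equation}
Taking a midpoint, we obtain
\begin{equation}\label{eq:selfdual}
\rho^{(i)}\in D\qquad\text{whenever }i^*=i.
\end{equation}

We give two constructions of $\Delta$, and then check that one of them always applies.

\begin{lem}\label{lem:first}
If $\rho^{(i)}\in D$ for all $i$, then $\Delta=\conv(W_0\rho_0)$ has the required properties.
\end{lem}

\begin{proof}
The polytope $\Delta\cap E^+$ is defined by the $2r$ inequalities
\[
\langle\phi,\gamma_j\rangle\geq0,\qquad\langle\rho_0-\phi,\omega_j\rangle\geq0 .
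\]
The set $\partial\Delta\cap E^+$ is the union over $i$ of its faces $\langle\rho_0-\phi,\omega_i\rangle=0$. By convexity of $D$, it suffices to treat a vertex $\phi$ of such a face.

For a given $j$, the two inequalities cannot both be equalities. Indeed, if the second is an equality, then $\rho_0-\phi$ is a non-negative combination of the $\gamma_l$ with $l\neq j$, and so $\langle\phi,\gamma_j\rangle\geq\langle\rho_0,\gamma_j\rangle>0$. At a vertex there are at least $r$ equalities, hence exactly one for each $j$. This means that $\rho_0-\phi=\rho_J$, where $J=\{j\mid\langle\phi,\gamma_j\rangle=0\}$ does not contain $i$. Now
\[
\rho_J=\tfrac12\bigl(\rho^{(i)}-w_J\rho^{(i)}\bigr),
\]
and $-\rho^{(i)}\in W_0\rho^{(i)}$. Therefore $\rho_J\in D$.
\end{proof}

If the root system is simply laced, all multiplicities are equal. In that case we rescale the inner product and the set $D$ so that $|\gamma_i|^2=2$ and $\rho_0=\sum_i\omega_i$. We write $j\sim i$ for adjacency in the Dynkin diagram.

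\begin{lem}\label{lem:second}
Suppose that the root system is simply laced, and that $s_1,\dots,s_r>0$ satisfy
\begin{equation}\label{eq:concave}
\rho_0-s_i\omega_i\in D\quad\text{and}\quad\frac2{s_i}\geq\sum_{j\sim i}\frac1{s_j}\qquad\text{for all }i.
\end{equation}
Then the required polytope exists.
\end{lem}

\begin{proof}
The inequalities say that $z=\sum_i\gamma_i/s_i$ lies in $E^+$. Put
\[
\Delta=\{\phi\mid\langle\phi,wz\rangle\leq1\text{ for all }w\in W_0\}.
\]
This set is bounded because $W_0$ acts irreducibly. For $\phi\in E^+$, the largest of the numbers $\langle\phi,wz\rangle$ is $\langle\phi,z\rangle$. So $\partial\Delta\cap E^+$ is the simplex with vertices $s_i\omega_i$, and we conclude by convexity of $D$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
If $w_0=-1$, then \eqref{eq:selfdual} and Lemma~\ref{lem:first} apply. The remaining types are $A_{n-1}$ with $n\geq3$, $D_n$ with $n\geq5$ odd, and $E_6$.

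\smallskip
\emph{Type $A_{n-1}$.} Choose $s$ with $\rho_0-s\omega_1\in D$. By~\eqref{eq:flip}, we also have $\rho_0-(n-s)\omega_{n-1}\in D$. As $\rho_0\notin D$, \eqref{eq:dominance} forces $0<s<n$. Identify $E$ with $\R^n/\R(1,\dots,1)$. For an integer $1\leq k\leq s$ we have
\begin{align*}
s\omega_1-\rho_0&=(s,1,\dots,k-1,\ k,\dots,n-1),\\
\tfrac sk\omega_k-\rho_0&=(\tfrac sk,\tfrac sk+1,\dots,\tfrac sk+k-1,\ k,\dots,n-1).
\end{align*}
The increasing sequences $(1,\dots,k-1,s)$ and $(\frac sk,\dots,\frac sk+k-1)$ have the same sum. In each of the first $k-1$ places, the second is at least as large as the first. So the second is majorized by the first, and is a convex combination of its permutations. Hence $\rho_0-\frac sk\omega_k\in D$.

By the symmetry of the diagram, $\rho_0-\frac{n-s}{n-k}\omega_k\in D$ for $s\leq k\leq n-1$. The function
\[
k\longmapsto\frac1{s_k}=\min\Bigl(\frac ks,\frac{n-k}{n-s}\Bigr)
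\]
is concave and vanishes at $0$ and $n$. Thus \eqref{eq:concave} holds.

\smallskip
\emph{Type $D_n$, $n=2p+1\geq5$.} By~\eqref{eq:selfdual}, $\rho^{(i)}\in D$ for $i\leq n-2$. In the standard coordinates, the conjugate of $\rho^{(1)}$ in $E^+$ is
\[
\nu=(n-2,n-3,\dots,1,0,0).
\]
The conjugate in $E^+$ of both $\rho^{(n-1)}$ and $\rho^{(n)}$ is
\[
\xi=(p,p,p-1,p-1,\dots,1,1,0).
\]
For $j\leq n-2$ we have $\xi_j=\lceil(n-j)/2\rceil\leq n-j-1=\nu_j$. Also $\xi_1\leq\nu_1-1$ and $\xi_{n-1}=\nu_{n-1}+1$. So each partial sum of $\xi$ is at most the corresponding partial sum of $\nu$. Since $\xi_n=\nu_n=0$, this gives $\xi\preceq\nu$. Hence $\xi\in D$, and Lemma~\ref{lem:first} applies.

\smallskip
\emph{Type $E_6$.} The diagram is the chain $1,3,4,5,6$, with $2$ attached to $4$. We write vectors in the basis of simple roots, so that the $i$-th coordinate of $\nu$ is $\langle\nu,\omega_i\rangle$. From~\cite[Plate V]{Bou},
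\begin{gather*}
\rho_0=(8,11,15,21,15,8),\qquad\omega_1=\tfrac13(4,3,5,6,4,2),\\
(|\omega_i|^2)_i=(\tfrac43,2,\tfrac{10}3,6,\tfrac{10}3,\tfrac43),\qquad(c_i)_i=(6,\tfrac{11}2,\tfrac92,\tfrac72,\tfrac92,6),
\end{gather*}
and $|\rho_0|^2=78$. Choose $s$ with $\rho_0-s\omega_1\in D$. Then $\rho_0-(12-s)\omega_6\in D$. By the symmetry of the diagram, we may assume that $s\leq6$.

We first find the conjugate $\nu(\tau)\in E^+$ of $\rho_0-\tau\omega_1$, for $\tau\leq6$. For $\tau\leq1$ it is $\rho_0-\tau\omega_1$ itself. Put $\mu_0=\omega_1$ and
\begin{gather*}
\mu_1=\mu_0-\gamma_1,\qquad\mu_2=\mu_1-\gamma_3,\qquad\mu_3=\mu_2-\gamma_4,\\
\mu_4=\mu_3-\gamma_2-\gamma_5,\qquad\mu_5=\mu_4-\gamma_4-\gamma_6 .
\end{gather*}
Continue the path with velocity $-\mu_j$ on $[j,j+1]$. Its values at $\tau=1,\dots,6$ are $\rho_0$ minus, respectively,
\[
\omega_1,\quad\omega_3,\quad\omega_4,\quad\omega_2+\omega_5,\quad\omega_4+\omega_6,\quad\omega_3+\omega_5 .
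\]
So the path stays in $E^+$. The vector $\mu_j$ is obtained from $\mu_{j-1}$ by reflecting in the roots that were subtracted, and these reflections fix the $j$-th corner. Hence this path is $\nu(\tau)$.

Since $\mu_0\succeq\dots\succeq\mu_4=\frac13(1,0,2,3,1,2)\succeq0$, we have $\nu(\tau)\succeq\nu(5)$ for $\tau\leq5$. By~\eqref{eq:dominance}, we may therefore assume that $5\leq s\leq6$. Then $\nu(s)$ lies on the segment joining
\[
\nu(5)=\tfrac13(16,21,29,39,28,14)\quad\text{and}\quad\nu(6)=(5,7,9,13,9,5).
\]
For both endpoints and every $i$, the $i$-th coordinate is at least $4|\omega_i|$. By~\eqref{eq:dominance}, $D$ contains the ball of radius $4$ about the origin. Now define
\[
s_1=s,\quad s_6=12-s,\quad s_2=\frac{11}2,\quad s_4=\frac{11}4,
\]
\[
\frac2{s_3}=\frac1{s_1}+\frac4{11},\qquad\frac2{s_5}=\frac1{s_6}+\frac4{11}.
\]
As $s_1,s_6\in[5,7]$, we have $s_3,s_5\in[\frac72,4]$. The point $\rho_0-s_i\omega_i$ lies in $D$ for $i=1,6$ by the choice of $s$, and for $i=2$ by~\eqref{eq:selfdual}. For the other indices we use
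\[
|\rho_0-s_i\omega_i|^2=78-c_i^2|\omega_i|^2+(c_i-s_i)^2|\omega_i|^2 .
\]
This is at most $\frac{21}2+\frac{10}3$ for $i=3,5$, and equals $\frac92+\frac{27}8$ for $i=4$. Both numbers are less than $16$.

It remains to check the inequalities in~\eqref{eq:concave}. They are equalities for $i=2,3,5$. For $i=1,6$ they follow from $s_1,s_6\leq7$ and $s_3,s_5\geq\frac72$. For $i=4$ the inequality reduces to $\frac1{s_1}+\frac1{s_6}\leq\frac4{11}$, and the left side is at most $\frac{12}{35}$. So Lemma~\ref{lem:second} applies.
\end{proof}

\section{Derivation of Margulis' inequality}

We need three classical facts about the spherical functions
\[
\varphi_\nu(g)=\int_Ke^{(\nu-\rho)(\sigma(gk))}\,dk,\qquad\nu\in\fa^*_{\mathbb C}.
\]
Here $dk=dm_K$ is the Haar probability measure of $K$.

\begin{thm}[Harish-Chandra, Kostant; see {\cite[Ch.~IV]{He}} and {\cite[Prop.~7.15]{Kn}}]\label{thm:HC}
We have $\varphi_{w\nu}=\varphi_\nu$ for all $w\in W$. For $T\geq0$ and $k\in K$ we have $\sigma(a_Tk)\in T\Pi$. There is $d\geq0$ such that $\varphi_0(a_T)\ll(1+T)^de^{-T\rho(Y)}$ for $T\geq0$.
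\end{thm}

Let $\Delta$ be the polytope given by Lemma~\ref{lem:main} for $D=D(\kappa)$. Let $P^-$ be the group of all $p\in G$ for which $\{a_tpa_{-t}\}_{t\geq0}$ is bounded. The product map $P^-\times H\to G$ is a diffeomorphism onto an open set, on which the Haar measure of $G$ is the product of left Haar measures.

\begin{cor}\label{cor:linear}
Let $\Omega\subset H$ be compact. For all $\phi\in\partial\Delta\cap E^+$, $k\in K$ and $T\geq0$,
\[
\int_\Omega e^{-\phi(\sigma(a_Thk))}\,dh\ll_\Omega(1+T)^de^{-\kappa T}.
\]
\end{cor}

\begin{proof}
Let $\Omega^-$ be a compact neighborhood of $e$ in $P^-$, and put $\Theta=K\Omega^-\Omega K$. For $p\in\Omega^-$ we have $\sigma(a_Tphk)=\sigma(a_Thk)+O(1)$. So the integral is at most a constant times
\[
\int_\Theta e^{-\phi(\sigma(a_Tg))}dg=\int_\Theta\int_Ke^{-\phi(\sigma(a_Tk'g))}dk'dg=\varphi_{\rho-\phi}(a_T)\int_\Theta e^{-\phi(\sigma(g))}dg,
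\]
where we used~\eqref{eq:cocycle}. Since $\rho_0-\phi\in D(\kappa)$, we have $\rho-\phi\leq\rho(Y)-\kappa$ on $\Pi$. Theorem~\ref{thm:HC} now gives
\[
\varphi_{\rho-\phi}(a_T)\leq e^{T(\rho(Y)-\kappa)}\varphi_0(a_T)\ll(1+T)^de^{-\kappa T}.\qedhere
\]
\end{proof}

\subsection{Construction of the Margulis function}
Define
\[
F(Z)=\max_{\phi\in\Delta}\phi(Z)\quad(Z\in\fs),\qquad u(x)=e^{F(\eta(x))}.
\]
The function $F$ is convex, Lipschitz and $W_0$-invariant, and $F(Z)\asymp|Z|$. By Lemma~\ref{lem:height}, $u\geq1$ is continuous and proper, and $u(gx)\asymp u(x)$ for $g$ in any fixed compact set.

Fix a smooth radial probability density $\theta$ supported in the unit ball of $\fs$. For $L\geq1$, let $F_L$ be the convolution of $F$ with $L^{-r}\theta(\cdot/L)$. It is smooth, convex and $W_0$-invariant. As $F$ is Lipschitz,
\begin{equation}\label{eq:smooth}
|F_L-F|\ll L,\qquad\|d^2F_L\|\ll1/L .
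\end{equation}

\begin{lem}\label{lem:gradient}
There is $c>0$, independent of $L$, with the following property. If $Z\in\fs^+$ and $|Z|\geq cL$, then $dF_L(Z)$ lies in $\partial\Delta\cap E^+$ and is a linear combination of those $\chi_i$ for which $\gamma_i(Z)>0$.
\end{lem}

\begin{proof}
Restrict $F_L$ to the line through $Z$ in the direction of the coroot $\gamma_i^\vee$. The restriction is convex and symmetric about the wall $\gamma_i=0$. Hence $dF_L(Z)(\gamma_i^\vee)\geq0$, with equality if $\gamma_i(Z)=0$. It remains to show that $dF_L(Z)\in\partial\Delta$.

For $Z_1\neq0$, let $\Delta(Z_1)$ be the proper face of $\Delta$ on which $\phi\mapsto\phi(Z_1)$ is maximal. Where $F$ is differentiable, $dF(Z_1)\in\Delta(Z_1)$. Since $\Delta$ has finitely many vertices, each unit vector $Z_0$ has a neighborhood in which $\Delta(Z_1)\subset\Delta(Z_0)$. Take a Lebesgue number for this cover of the unit sphere. By homogeneity, if $c$ is large and $|Z|\geq cL$, then all values of $dF$ on the ball of radius $L$ about $Z$ lie in a single proper face. So does their average $dF_L(Z)$.
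\end{proof}

\begin{prop}\label{prop:step}
For every compact $\Omega\subset H$ there is a constant $C$ with the following property. For each $T\geq0$ there are a continuous function $u_T\asymp_Tu$ and a constant $b_T$ such that, for all $x\in X$,
\[
\int_\Omega u_T(a_Thx)\,dh\leq C(1+T)^de^{-\kappa T}u_T(x)+b_T .
\]
\end{prop}

\begin{proof}
Take $M$ from Lemma~\ref{lem:height} for $\Theta=a_T\Omega$. Put $L=M^2$ and $u_T=e^{F_L\circ\eta}$. By~\eqref{eq:smooth}, $u_T\asymp_Tu$.

Given $x$, define $Z\in\fs^+$ by
\[
\gamma_i(Z)=\begin{cases}\gamma_i(\eta(x))&\text{if }\gamma_i(\eta(x))\geq M,\\0&\text{otherwise.}\end{cases}
\]
The numbers $\gamma_i(\eta(x))$ are bounded below, so $|Z-\eta(x)|\ll M$. The points $x$ with $|Z|<cL$ form a relatively compact set, and we choose $b_T$ to bound the integral there.

Suppose that $|Z|\geq cL$, and put $\phi=dF_L(Z)$. Let $g\in a_T\Omega$. The segment from $\eta(x)$ to $\eta(gx)$ has length at most $M$ and lies within distance $O(M)$ of $Z$. By~\eqref{eq:smooth},
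\[
F_L(\eta(gx))-F_L(\eta(x))=\phi(\eta(gx)-\eta(x))+O(M^2/L).
\]
By Lemma~\ref{lem:gradient}, $\phi$ is a combination of those $\chi_i$ to which \eqref{eq:height} applies. So the right side equals $-\phi(\sigma(gk_x))+O(1)$, and
\[
u_T(a_Thx)\ll u_T(x)\,e^{-\phi(\sigma(a_Thk_x))}\qquad(h\in\Omega),
\]
with a constant independent of $T$. As $\phi\in\partial\Delta\cap E^+$, Corollary~\ref{cor:linear} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts (1) and (2)]
Let $t=\log R$ and $e^{-\kappa t}<\alpha<1$. Take $\Omega$ from Lemma~\ref{lem:walk}, and then $C$ from Proposition~\ref{prop:step}. Choose $n$ so large that $T=nt$ satisfies $C(1+T)^de^{-\kappa T}\leq\alpha^n$. By Lemma~\ref{lem:walk},
\[
A_R^nu_T(x)\leq\int_\Omega u_T(a_Thx)\,dh\leq\alpha^nu_T(x)+b_T .
\]
We pass from $n$ steps to one step by a standard device for Markov chains. Put $f=\sum_{j=0}^{n-1}\alpha^{-j}A_R^ju_T$. This function is continuous and comparable to $u$, and
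\[
A_Rf-\alpha f=\alpha^{1-n}A_R^nu_T-\alpha u_T\leq\alpha^{1-n}b_T .
\]
This proves (1).

For (2) we may assume $\varepsilon<\kappa$. Let $B'\subset H$ be a compact set containing $B$ in its interior. Fix $t$ so large that Lemma~\ref{lem:walk}(2) applies to the pair $B\subset B'$. Let $A'$ be the averaging operator defined by $B'$ and $t$. Take $f$ from (1) for $A'$ and $\alpha=e^{-(\kappa-\varepsilon)t}$. For $T\geq t$ and $n=\lfloor T/t\rfloor$,
\[
\int_Bu(a_Thx)\,dh\ll\int_Bf(a_{nt}hx)\,dh\ll(A')^nf(x)\leq\alpha^nf(x)+\frac\beta{1-\alpha}.
\]
For $T<t$ the left side is $\ll u(x)$. This proves (2).
\end{proof}

\begin{ex}\label{ex:SL}
Let $\mathbf G=SL_n$ and $\lambda_1\geq\dots\geq\lambda_n$. The type $A$ argument of Section~\ref{sec:roots} shows that $D(\kappa_1)$ meets all the lines, because it meets the first. Hence $\kappa=\kappa_1$. By~\eqref{eq:dual}, $\kappa_1$ is the maximum of the concave function
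\[
s\longmapsto\rho(Y)-\max_{w\in W}(\rho-s\omega_1)(wY).
\]
Sorting the vector $(s,1,\dots,n-1)$, we see that this function equals $\lambda_1+\dots+\lambda_s$ at $s=0,1,\dots,n$, and is affine between consecutive integers. So $\kappa=\sum_{\lambda_j>0}\lambda_j$, and Theorem~\ref{thm:lattices} is a case of Theorem~\ref{thm:main}.
\end{ex}

\begin{ex}\label{ex:Sp}
Let $\mathbf G=Sp_{2n}$, and let $Y$ have eigenvalues $\pm\lambda_j$, where $\lambda_1\geq\dots\geq\lambda_n\geq0$. Here $w_0=-1$, so $\kappa_k=\rho(Y)-\max_w\rho^{(k)}(wY)$ by~\eqref{eq:flip}. We have $\rho=(n,\dots,1)$ and $\rho^{(1)}=(0,n-1,\dots,1)$. The vector $\rho^{(k)}$ is the midpoint of two signed permutations of
\[
(k-1,\dots,1,0,n-k,\dots,1),
\]
and this vector is bounded entrywise by a permutation of $\rho^{(1)}$. Hence $\rho^{(k)}\in\conv(W\rho^{(1)})$, and $\kappa=\kappa_1=\lambda_1+\dots+\lambda_n$.
\end{ex}

\subsection{Optimality of the constant}
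We show that excursions of length $T$ into the cusp occur with probability $\gg e^{-\kappa T}$.

\begin{lem}\label{lem:edge}
Let $Z$ lie on an edge of $\Pi$. There is $C$ such that, for all $T\geq0$,
\[
m_K\{k\mid|\sigma(a_Tk)-TZ|\leq C\}\gg e^{-T\rho(Y-Z)}.
\]
\end{lem}

\begin{proof}
Multiply the law of $\sigma(a_Tk)$ by $e^{-\rho}$. The resulting measure on $\fa$ has Laplace transform $\nu\mapsto\varphi_\nu(a_T)$, so it is $W$-invariant. The lemma says that this measure gives mass $\gg e^{-T\rho(Y)}$ to the ball of radius $C$ about $TZ$. We may therefore replace $Z$ by a $W$-conjugate.

Every face of $\Pi$ is conjugate to the convex hull of the orbit of $Y$ under a group generated by simple reflections. So we may assume that the edge joins $Y$ to its reflection in a simple root $\gamma$ of $\fa$. Then
\[
TZ=TY-2\tau\gamma^\vee,\qquad0\leq2\tau\leq T\gamma(Y).
\]
Put $b=\exp(\tau\gamma^\vee)$.

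Write the group opposite to $N$ as $\bar N=\bar U\bar N_\gamma$. Here $\bar N_\gamma=\exp(\fg_{-\gamma}+\fg_{-2\gamma})$, and $\bar U$ corresponds to the other negative roots. Fix compact sets of positive measure $\Omega_1\subset\bar U$ and $\Omega_2\subset\bar N_\gamma\setminus\{e\}$, and consider the elements
\[
\bar n=n_1b^{-1}n_2b,\qquad n_1\in\Omega_1,\ n_2\in\Omega_2 .
\]
Since $\rho(\gamma^\vee)=\dim\fg_\gamma+2\dim\fg_{2\gamma}$, they form a set of Haar measure $\asymp e^{2\tau\rho(\gamma^\vee)}$ in $\bar N$.

As $2\tau\leq T\gamma(Y)$, the element $a_T\bar na_{-T}$ is bounded. Hence $\sigma(a_T\bar n)=TY+O(1)$. The Bruhat decomposition in rank one gives $n_2=n\dot wp$, where $\dot w\in K$ represents the reflection in $\gamma$, and where $n\in\exp(\fg_\gamma+\fg_{2\gamma})$ and $p\in Z_K(\fa)\exp(\fa)N$ are bounded. So
\[
\bar n=n_1(b^{-1}nb)\dot w\cdot bpb,\qquad\text{and}\qquad\sigma(\bar n)=2\tau\gamma^\vee+O(1).
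\]
By~\eqref{eq:cocycle}, $\sigma(a_T\mathsf k(\bar n))=TZ+O(1)$.

Up to a constant, the invariant measure on $K/Z_K(\fa)$ is the image under $\mathsf k$ of $e^{-2\rho(\sigma(\bar n))}d\bar n$; see \cite[Ch.~I, Thm.~5.20]{He}. So the set in the lemma has measure
\[
\gg e^{2\tau\rho(\gamma^\vee)}e^{-4\tau\rho(\gamma^\vee)}=e^{-T\rho(Y-Z)}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:excursion}
For every compact $Q\subset X$ there is a compact $Q'\subset X$ such that, for all $T\geq0$, the set
\[
\cE_T=\{y\in Q'\mid a_Ty\in Q'\text{ and }a_sy\notin Q\text{ for all }s\in[0,T]\}
\]
satisfies $m(\cE_T)\gg_Qe^{-\kappa T}$.
\end{prop}

\begin{proof}
Choose $i$ with $\kappa_i=\kappa$. The minimum in~\eqref{eq:kappa} is attained at a vertex of $\Pi\cap\ker\chi_i$, and such a vertex lies on an edge of $\Pi$. By Lemma~\ref{lem:edge}, there is $C$ such that
\[
K_T=\{k\in K\mid|\chi_i(\sigma(a_Tk))|\leq C\}
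\]
has measure $\gg e^{-\kappa T}$. The function $s\mapsto\|a_skv_i\|^2$ is a positive combination of exponentials, hence convex. Therefore
\begin{equation}\label{eq:short}
\|a_skv_i\|\leq e^C\|v_i\|\qquad(k\in K_T,\ 0\leq s\leq T).
\end{equation}

Let $P^1$ be the stabilizer of $v_i$ in $G$. Since $\mathbf P_i$ is maximal, the identity component of the stabilizer of $v_i$ in $\mathbf G$ has no non-trivial rational characters. By the theorem of Borel and Harish-Chandra~\cite[13.2]{Bo}, $\Gamma^1=\Gamma\cap P^1$ is a lattice in $P^1$. Fix a compact set $Q_1\subset P^1/\Gamma^1$ of invariant probability measure at least $3/4$.

Let $b_\tau$ be a one-parameter subgroup of $\exp(\fs)$ with $b_\tau v_i=e^{-\tau}v_i$. Then $G=K\{b_\tau\}P^1$. The invariant measure on $G/\Gamma^1$ is the image under $(k,\tau,z)\mapsto kb_\tau z$ of the product measure on $K\times\R\times P^1/\Gamma^1$, weighted by a positive continuous function of $\tau$. Fix $\tau_0$ with $e^{C-\tau_0}\|v_i\|<\min_Qd_i$.

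For $k\in K_T$ and $\tau\in[\tau_0,\tau_0+1]$, the Iwasawa decomposition gives
\[
a_Tkb_\tau=k'b_{\tau'}p,\qquad k'\in K,\quad|\tau'-\tau|\leq C,\quad p\in P^1 .
\]
The set $Q_1\cap p^{-1}Q_1$ has measure at least $1/2$. So the points $kb_\tau z$ with $z\in Q_1\cap p^{-1}Q_1$ form a set of measure $\gg e^{-\kappa T}$ in $G/\Gamma^1$. These points and their images under $a_T$ lie in the compact set
\[
K\{b_\tau\mid|\tau-\tau_0|\leq C+1\}Q_1 .
\]
Let $Q'$ be its image in $X$. The projection to $X$ has bounded multiplicity on this compact set, so the images $y$ of our points form a set of measure $\gg e^{-\kappa T}$. By~\eqref{eq:short}, $d_i(a_sy)\leq e^{C-\tau_0}\|v_i\|$ for $0\leq s\leq T$. Hence $y\in\cE_T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part (3)]
Suppose that a proper function $f$ satisfies~\eqref{eq:margulis}. Adding a constant, we may assume that $f\geq1$. Let $\alpha'>\alpha$. Then $A_Rf\leq\alpha'f$ outside some compact set $Q$. By induction, the walk of Lemma~\ref{lem:walk} satisfies
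\[
\mathbb P(x_0,\dots,x_{n-1}\notin Q)\leq\mathbb E\bigl[f(x_n)\mathbf 1_{\{x_0,\dots,x_{n-1}\notin Q\}}\bigr]\leq(\alpha')^nf(x_0).
\]
Apply Proposition~\ref{prop:excursion} to the compact set $\Omega Q$. If $\bar h_nx_0\in\cE_{nt}$, then Lemma~\ref{lem:walk}(1) shows that $x_0\in\Omega^{-1}Q'$ and that $x_j\notin Q$ for all $j\leq n$. By the invariance of $m$ and Fubini's theorem,
\[
e^{-\kappa nt}\ll m(\cE_{nt})=\int_X\mathbb P(\bar h_nx_0\in\cE_{nt})\,dm(x_0)\leq(\alpha')^n\sup_{\Omega^{-1}Q'}f .
\]
Letting $n\to\infty$ and then $\alpha'\to\alpha$, we get $\alpha\geq e^{-\kappa t}=R^{-\kappa}$.
\end{proof}

\section{Some applications}

\subsection{Recurrence of translates}

\begin{proof}[Proof of Theorem~\ref{thm:recurrence}]
We may assume $\varepsilon<\kappa$. Take $B'$, $t$ and $A'$ as in the proof of Theorem~\ref{thm:main}(2), and run the walk with steps in $B'$. Let $f\asymp u$ be a Margulis function for $A'$ with constant $e^{(\varepsilon/2-\kappa)t}$. Put $f_1=f+c$, where $c\geq1$ and $\beta\leq(e^{\varepsilon t}-1)c$. Then $A'f_1\leq e^{\varepsilon t}f_1$ everywhere, and $A'f_1\leq e^{(\varepsilon-\kappa)t}f_1$ outside some compact set $Q_0$.

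Let $N_n$ be the number of indices $0\leq j<n$ with $x_j\notin Q_0$. By induction,
\[
\mathbb E\bigl[e^{\kappa tN_n}f_1(x_n)\bigr]\leq e^{\varepsilon tn}f_1(x_0).
\]
Put $Q=\bigcup_{0\leq s\leq t}a_s\Omega Q_0$. Lemma~\ref{lem:walk}(1) gives $\ell_{nt}(\bar h_nx_0,Q)\leq tN_n$. Taking $n=\lfloor T/t\rfloor+1$ and using Lemma~\ref{lem:walk}(2), we obtain the estimate.

Let $Q'$ be any compact set. Integrating the estimate over $x\in B^{-1}Q'$ gives
\begin{equation}\label{eq:haar}
\int_{Q'}e^{\kappa\,\ell_T(y,Q)}\,dm(y)\ll_{Q'}e^{\varepsilon T}.
\end{equation}
If the theorem held for some $\kappa'>\kappa$, then so would \eqref{eq:haar}. Proposition~\ref{prop:excursion} would then give $e^{(\kappa'-\kappa)T}\ll e^{\varepsilon T}$, which is false for $\varepsilon<\kappa'-\kappa$.
\end{proof}

A point $y$ \emph{diverges on average} if $\ell_T(y,Q)/T\to1$ for every compact $Q$. Guan and Shi~\cite{GS} proved that such points do not have full dimension. The covering argument of~\cite{KKLM} now gives an explicit bound. Let $\lambda$ be the largest eigenvalue of $\operatorname{ad}Y$.

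\begin{cor}
For every $x\in X$, the set of $h\in H$ for which $hx$ diverges on average has Hausdorff dimension at most $\dim H-\kappa/\lambda$.
\end{cor}

\begin{proof}
Since $B$ is arbitrary, it suffices to consider $h$ in a compact subset $B_0$ of its interior. Take $Q$ from Theorem~\ref{thm:recurrence}, let $O$ be the closed unit ball of $G$, and put
\[
S_n=\{h\in B_0\mid\ell_n(hx,OQ)\geq(1-\varepsilon)n\}.
\]
If $h'$ is within distance $e^{-\lambda n}$ of $S_n$, then $\ell_n(h'x,Q)\geq(1-\varepsilon)n$. For large $n$, the set of such $h'$ therefore has volume $\ll u(x)e^{(\varepsilon-(1-\varepsilon)\kappa)n}$. So $S_n$ is covered by $\ll u(x)e^{(\lambda\dim H+\varepsilon-(1-\varepsilon)\kappa)n}$ balls of radius $e^{-\lambda n}$. Each $h$ in question lies in $S_n$ for all large $n$. Letting $\varepsilon\to0$ gives the bound.
\end{proof}

For instance, take $\mathbf G=Sp_{2n}$ and $a_t=\diag(e^tI_n,e^{-t}I_n)$. Then $H$ is the space of symmetric $n\times n$ matrices, and by Example~\ref{ex:Sp} the bound is $n^2/2$.

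\subsection{Entropy in the cusp}
A subset of $X$ is \emph{$(n,\zeta)$-separated} if any two of its points $y\neq y'$ satisfy $\operatorname{dist}(a_jy,a_jy')>\zeta$ for some integer $0\leq j<n$. We use two standard facts.

The first is Katok's inequality~\cite{Kat}, which does not require compactness of the space~\cite{Ri}. Let $\mu$ be ergodic, let $S$ be a compact set with $\mu(S)>0$, and let $N(S,n,\zeta)$ be the largest size of an $(n,\zeta)$-separated subset of $S$. Then
\begin{equation}\label{eq:katok}
h_\mu(a_1)\leq\lim_{\zeta\to0}\liminf_{n\to\infty}\frac1n\log N(S,n,\zeta).
\end{equation}

The second is Misiurewicz's construction~\cite[proof of Thm.~8.6]{Wa}. For $n$ in a sequence tending to infinity, let $S_n$ be an $(n,\zeta)$-separated set, and suppose that all points $a_jy$ with $y\in S_n$ and $0\leq j<n$ lie in one compact set. Then some limit point $\mu$ of the measures
\[
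\frac1{n|S_n|}\sum_{y\in S_n}\sum_{j=0}^{n-1}\delta_{a_jy}
\]
is an invariant probability measure with $h_\mu(a_1)\geq\limsup\frac1n\log|S_n|$.

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Let $O$ be the closed unit ball of $G$.

\smallskip
\emph{The upper bound.} Take $Q$ from Theorem~\ref{thm:recurrence}. We prove~\eqref{eq:entropy} for the compact set $Q_1=\bigcup_{0\leq s\leq1}a_{-s}OQ$. By ergodic decomposition we may assume that $\mu$ is ergodic.

Let $\delta<\mu(X\setminus Q_1)$. By the ergodic theorem there is a compact set $S$ of positive measure such that, for all large $n$ and all $y\in S$, at least $\delta n$ of the points $y,a_1y,\dots,a_{n-1}y$ lie outside $Q_1$. Let $\zeta<1$ be smaller than the injectivity radius on $S$, and put
\[
O_n=\{g\in G\mid\operatorname{dist}(a_sga_{-s},e)\leq\zeta/2\text{ for }0\leq s\leq n\}.
\]
The coordinates $P^-\times H$ show that $O_n$ has Haar measure $\gg_\zeta e^{-2\rho(Y)n}$. As $y$ runs over an $(n,\zeta)$-separated subset of $S$, the sets $O_ny$ are disjoint. They consist of points $y'\in OS$ with $\ell_n(y',Q)\geq\delta n$. By~\eqref{eq:haar},
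\[
N(S,n,\zeta)\ll_{S,\zeta}e^{(2\rho(Y)-\delta\kappa+\varepsilon)n}.
\]
Now \eqref{eq:katok} gives~\eqref{eq:entropy}.

\smallskip
\emph{The lower bound.} We concatenate long excursions. Let $Q$ be any compact set, and let $\Omega$ be the set of Lemma~\ref{lem:walk} for $t\geq1$. Apply Proposition~\ref{prop:excursion} to $O\Omega^{-1}Q$, obtaining $Q'$ and $\cE_T$, and put $Q_2=OQ'$. Choose a compact symmetric neighborhood $O^-$ of $e$ in $P^-$ such that $a_sO^-a_{-s}\subset O$ for all $s\geq0$.

We claim that there is an integer $t_0\geq1$ such that
\begin{equation}\label{eq:connect}
a_{t_0}Bx\cap O^-y\neq\emptyset\qquad\text{for all }x,y\in Q_2 .
\end{equation}
Let $U$ be a small neighborhood of $e$ in $G$. The flow is mixing by Moore's theorem. By compactness, there is $t_0$ such that $a_{t_0}Ux$ meets $Uy$ for all $x,y\in Q_2$. Thus $a_{t_0}phx=gy$ with small $p\in P^-$, $h\in H$ and $g\in G$. Write the small element $(a_{t_0}p^{-1}a_{-t_0})g$ as $h'p'$, with small $h'\in H$ and $p'\in P^-$. Then
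\[
a_{t_0}\cdot(a_{-t_0}h'^{-1}a_{t_0})h\cdot x=p'y .
\]
Here smallness depends only on $U$ and not on $t_0$, so the claim follows.

For an integer $T\geq0$ and $x\in Q_2$, put
\[
B_x=\{h\in B\mid a_{t_0}hx\in O^-\cE_T\}.
\]
By~\eqref{eq:connect}, $\cE_T\subset O^-a_{t_0}B_xx$. Hence $\vol(B_x)\geq ce^{-\kappa T}$, with $c>0$ independent of $x$ and $T$.

Run the walk with $t=t_0+T$ from a point $x_0\in Q_2$. If $x_{j-1}\in Q_2$ and $h_j\in B_{x_{j-1}}$, then $a_{-s}x_j\in Oa_{T-s}\cE_T$ for $0\leq s\leq T$. So $x_j\in Q_2$, and $a_{-s}x_j\notin\Omega^{-1}Q$ for these $s$. The probability that this happens for all $j\leq n$ is at least $(ce^{-\kappa T})^n$.

By Lemma~\ref{lem:walk}, the corresponding values of $\bar h_n$ form a set $\Omega_n\subset\Omega$ of volume at least $(ce^{-\kappa T})^n$. For $h\in\Omega_n$, the orbit of $hx_0$ avoids $Q$ during each of the intervals $[jt-T,jt]$, $1\leq j\leq n$. Up to time $nt$ it stays in the compact set $Q_3=\bigcup_{0\leq s\leq t}a_s\Omega Q_2$.

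Let $\zeta$ be small compared with the injectivity radius on $Q_3$, and divide $\Omega$ into finitely many pieces of diameter at most $\zeta$. Suppose that $h,h'\in\Omega_n$ lie in the same piece, and that the orbits of $hx_0$ and $h'x_0$ are $2\zeta$-close at all integer times $0\leq j<nt$. By induction on $j$, the element $a_jh'h^{-1}a_{-j}$ is within distance $2\zeta$ of $e$ at all these times. For fixed $h$, this confines $h'$ to a set of volume $\ll e^{-2\rho(Y)nt}$. So a maximal $(nt,\zeta)$-separated subset of $\Omega_nx_0$ has size
\[
\gg_\zeta(ce^{-\kappa T})^ne^{2\rho(Y)nt}.
\]
Misiurewicz's construction gives an invariant probability measure $\mu$ with
\[
\mu(\operatorname{int}Q)\leq\frac{t_0}{t_0+T},\qquad h_\mu(a_1)\geq2\rho(Y)-\frac{\kappa T-\log c}{t_0+T}.
\]
Let $Q$ run through an exhaustion of $X$, and take $T$ large enough for each $Q$. We obtain $\mu_n\to0$ with $\liminf h_{\mu_n}(a_1)\geq2\rho(Y)-\kappa$. By~\eqref{eq:entropy}, the entropies converge to this value.
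\end{proof}

\end{document}
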